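# The DG 1-shifted Yangian of a vertex algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach a DG 1-shifted Yangian $Y(V)$ to every vertex operator algebra $V$ of CFT type, and more generally to every conic DG vertex algebra. It quantizes a 1-shifted Manin triple, obtained from a canonical resolution of $V$ with linear operator products and a quadratic differential.

We show that derived conformal blocks on the sphere identify the derived category of positive energy modules over this resolution with that of $Y(V)$. When $V$ is freely generated, as universal W-algebras are, the former is the usual derived category of $V$-modules. The equivalence takes fusion to the meromorphic tensor product. This proves, for these vertex algebras, conjectures of Dimofte, Niu and Py.

As an application, we obtain a Künneth formula for genus zero conformal blocks, which accounts for the spurious states in Nahm's fusion algorithm.

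## 1 Introduction

Kazhdan and Lusztig [KL] described the fusion of modules over an affine Lie algebra by the coproduct of a quantum group. For a general vertex algebra $V$, fusion is defined by a universal property [HLZ]. It is computed by the algorithm of Nahm, Gaberdiel and Kausch [N, GK, KR], which starts from the quotient $M/C_1(M)$ by the span of the vectors $a_{(-1)}m$ with $a$ of positive weight. The corresponding quotient of a fusion product is an image of $M/C_1(M)\otimes N/C_1(N)$. There can be a kernel, the *spurious states*, so $M\mapsto M/C_1(M)$ fails to be a fiber functor.

In another direction, Niu and Py [NP] quantized 1-shifted Lie bialgebras. From the loop algebra of $T^*[-1]\mathfrak g$ they obtained a DG algebra whose modules can be tensored at distinct points, once the differential is corrected by an $r$-matrix. Dimofte, Niu and Py [DNP] axiomatized this structure, and conjectured that it governs line operators in every perturbative 3d holomorphic-topological theory. For a boundary vertex algebra of such a theory, they made three further predictions [DNP, §1.3]:

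- derived conformal blocks give an equivalence between its modules and those of the Yangian;
- this equivalence takes fusion to the meromorphic tensor product;
- Euler characteristics of derived conformal blocks are therefore multiplicative.

We construct the Yangian directly from the vertex algebra and prove these statements. We call a DG vertex algebra *conic* if $V=\mathbb C\mathbf 1\oplus V_+$, where $V_+$ has positive weights, its weight spaces are finite-dimensional, and $\partial$ is injective on it. Every vertex operator algebra of CFT type is conic. We assume no rationality, cofiniteness or finite generation. The structure we obtain is a strict form of the one in [DNP], with no higher products.

**Definition 1.1.** A *DG 1-shifted Yangian* consists of a graded Lie algebra $\mathfrak l$ with a locally nilpotent derivation $T$, a differential $q$ on a completion $Y$ of $U(\mathfrak l)$, and a degree one tensor $\mathbf r(z)\in\mathfrak l\widehat\otimes\mathfrak l[[z^{-1}]]$. With $\tau_z=e^{zT}$ and $\Delta_z=(\tau_z\otimes1)\Delta$, we require
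$$\tau_zq=q\tau_z,\qquad(\tau_v\otimes\tau_w)\mathbf r(z)=\mathbf r(z+v-w),\qquad\sigma\mathbf r(-z)=\mathbf r(z),\tag{1.1}$$
$$(q\otimes1+1\otimes q)\mathbf r(z)+\mathbf r(z)^2=0,\qquad\Delta_zq=(q\otimes1+1\otimes q+[\mathbf r(z),-])\Delta_z,\tag{1.2}$$
$$[\mathbf r^{12}(w),\mathbf r^{13}(z+w)]+[\mathbf r^{12}(w),\mathbf r^{23}(z)]+[\mathbf r^{13}(z+w),\mathbf r^{23}(z)]=0.\tag{1.3}$$
Identities between maps are imposed on $\mathfrak l$, and infinite sums are read as operators on tensor products of modules.

The apparent obstacle is that operator products are nonlinear, so no Lie algebra has the same modules as $V$. Our first result moves the nonlinearity into a differential. Below, $\mathcal D$ denotes the derived category of DG modules with weights bounded below.

**Theorem 1.2** (Theorems 2.2 and 2.3). *Every conic $V$ has a functorial resolution $A(V)\to V$, where $A(V)$ is the enveloping vertex algebra of a Lie conformal algebra and its differential is at most quadratic on generators. If $V$ is freely generated, then $\mathcal D(V)\simeq\mathcal D(A(V))$.*

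The quadratic part of the differential is a 1-shifted cobracket on the modes, and we quantize a Lagrangian subalgebra of the double.

**Theorem 1.3** (Theorems 3.3, 4.2 and 5.2). *Every conic $V$ has a canonical DG 1-shifted Yangian $Y(V)$, and there are mutually inverse equivalences*
$$K:\mathcal D(A(V))\rightleftarrows\mathcal D(Y(V)):L.$$
*The functor $K$ is the derived functor of $M\mapsto M/C_1(M)$, and $L(\mathbb C)\simeq V$.*

For distinct points $z_i\in\mathbb C$, let $\bigotimes\{E_i,z_i\}$ be the tensor product of $Y$-modules $E_i$, with differential $\sum d_{E_i}+\sum_{i<j}\mathbf r^{ij}(z_i-z_j)$.

**Theorem 1.4** (Section 5.3). *Place modules $M_i$ at the points $z_i$, and set $E=\bigotimes\{KM_i,z_i\}$.*

- *The complex $E$ computes their derived conformal blocks, with decay at infinity.*
- *Their completed derived fusion product is the completion of $L(E)$.*
- *For ordinary modules, the intertwining maps into a module $W$ are the elements of $H^0\operatorname{Hom}_Y(E,\overline{KW})$.*

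**Remark 1.5.** The results have three limits. If $V$ is not freely generated, we work with modules over its resolution, and do not claim that $\mathcal D(A(V))$ equals $\mathcal D(V)$. Our derived fusion product is a completed module, and we do not prove that its cohomology comes from grading-restricted modules. Finally, we do not treat curved boundary algebras or fields of non-positive weight.

### 1.1 Physical interpretation: lines ending on a boundary

Suppose that $V$ lives on the boundary of a 3d holomorphic-topological theory. In the picture of [DNP], $KM$ is the state space on a sphere pierced by the line ending on $M$. Conversely, $LE$ is the space of boundary operators at the end of the line with state space $E$. Theorem 1.3 identifies $\operatorname{Ext}_Y(\mathbb C,\mathbb C)$ with the self-extensions of the vacuum, which are expected to be the bulk local operators [CDG].

Our $\mathbf r(z)$ is always given by the free-field formula (5.3). The non-renormalization found in [DNP] for quasi-linear theories thus holds algebraically for any conic boundary algebra, after auxiliary fields are added. No proof below uses this interpretation.

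### 1.2 Relation to earlier work

The double construction and the Yangian of $T^*[-1]\mathfrak g$ are due to [NP]. The Yangian axioms are verified in [DNP] for $\mathcal N=2$ gauge theories with matter and superpotential. Related Koszul duals are studied by field theory in [Z].

Our resolution is a vertex analogue of Quillen's bar–cobar resolution [Q], and of Tamarkin's Lie bialgebra structure on the Harrison complex [T]. For principal W-algebras, a DG presentation with linear brackets is used for quantization in [GWB]. The quadratic chiral algebras of [GLZ] are a different notion, concerning relations.

The functors $K$ and $L$ follow the pattern of Positselski's relative nonhomogeneous Koszul duality [P]. Inducing at several points and completing at infinity are ideas of [KL].

### 1.3 Structure of the paper and future directions

**Structure of the paper**

- Section 2 constructs the resolution and compares derived categories.
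- Section 3 constructs the Manin triple and its quantization.
- Section 4 proves the equivalence.
- Section 5 constructs $\mathbf r(z)$ and treats conformal blocks and fusion.

**Future directions**

- One would like to allow curvature, and so reach the matrix factorization categories of [DNP].
- On curves of higher genus, Section 5 should produce dynamical 1-shifted $r$-matrices.

### 1.4 Conventions

Vector spaces are complex. They are graded by cohomological degree, by a parity $|\cdot|$ which governs signs, and by a weight in $\frac1\nu\mathbb Z$ for a fixed $\nu$. Differentials are odd, of degree one and weight zero. Shifts change parity as well as degree. We write $\sigma$ for the graded flip, $\Delta$ for the primitive coproduct, and $\vee$ for graded duals. The letters $\epsilon,\eta,\zeta$ denote odd parameters of degree $-1$ and weight zero.

The mode $a_{(n)}$ has weight $\operatorname{wt}a-n-1$. Unless stated otherwise, **modules are graded with weights bounded below**. Their weight spaces may be infinite-dimensional. *Ordinary* means concentrated in cohomological degree zero.

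## 2 Quadratic resolutions of vertex algebras

### 2.1 Quadratic vertex algebras and their modes

Let $\mathfrak L=\mathbb C\mathbf 1\oplus\mathfrak L_+$ be a graded Lie conformal algebra, with $\mathbf 1$ central and $\partial\mathbf 1=0$. Assume $\mathfrak L_+=\mathbb C[\partial]\otimes\mathfrak u$, where $\mathfrak u$ has positive weights and finite-dimensional weight spaces. Let $A$ be the enveloping vertex algebra, with $\mathbf 1$ identified with the vacuum. We use three standard facts (see [BK]).

- Vertex algebra maps out of $A$ are the Lie conformal maps out of $\mathfrak L$ that preserve $\mathbf 1$.
- Let $\mathcal F_kA$ be spanned by normally ordered products of at most $k$ elements of $\mathfrak L$. Then $\operatorname{gr}A=S(\mathfrak L_+)$, and $\lambda$-brackets take $\mathcal F_j\otimes\mathcal F_k$ to $\mathcal F_{j+k-1}[\lambda]$.
- $A$-modules are the modules over the Lie algebra of modes $\mathfrak h=\mathfrak b\oplus\mathbb C\oplus\mathfrak a$ on which $\mathbb C$ acts by scalars in the standard way. Here $\mathfrak b=\mathfrak u\otimes t^{-1}\mathbb C[t^{-1}]$ and $\mathfrak a=\mathfrak u[t]$ are subalgebras, and $u_{(n)}=ut^n$.

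**Definition 2.1.** A DG vertex algebra is *quadratic* if it has the form $(A,d)$ with $d\mathfrak L\subset\mathcal F_2A$.

For $a\in\mathfrak L_+$ we can then write, with $a^0,a',a''\in\mathfrak L_+$,
$$da=a^0+\sum:\!a'a''\!:.\tag{2.1}$$
For $x=a_{(n)}$ we set $dx=(da)_{(n)}$. This operator is computed by
$$(:\!ab\!:)_{(n)}=\sum_{k\ge0}\left(a_{(-k-1)}b_{(n+k)}+(-1)^{|a||b|}b_{(n-k-1)}a_{(k)}\right).\tag{2.2}$$

Fix a homogeneous basis $\{u\}$ of $\mathfrak u$. The mode $u_{(n)}$ has *label* $\operatorname{wt}u$ and *depth* $-n-1$, and these add up to its weight. Both are extended additively to monomials. Comparing weights in $\mathfrak L$ gives the following.

> **(L)** The commutator of two modes has label strictly less than the sum of their labels. The operator $(du)_{(n)}$ is a sum of monomials of label at most $\operatorname{wt}u$.

### 2.2 The canonical resolution

**Theorem 2.2.** *For every conic $V$ there are a quadratic $A(V)$ and a quasi-isomorphism $\pi:A(V)\to V$, functorial in $V$. If $V$ is ordinary, then $A(V)$ lies in degrees $\le0$.*

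*Proof.* First forget the differential of $V$. Superscripts will denote a new grading, the resolution degree, which is added to the cohomological degree. Let $\mathfrak L^0=V$, and let $\pi:A^0\to V$ be the canonical map from its envelope.

*Construction.* Suppose we have a Lie conformal algebra $\mathfrak L^0\oplus\dots\oplus\mathfrak L^{-n}$ and an operator $d$ on the part of its envelope of degree $\ge-n$. Assume that $d$ obeys the Leibniz rule in this range, and that $d^2=0$ and $\pi d=0$. Put
$$Z^0=\ker\pi\cap\mathcal F_2A^0,\qquad Z^{-j}=\ker d\cap\mathcal F_2A^{-j},$$
and assume that $d:\mathfrak L^{-j}\to Z^{1-j}$ is bijective for $1\le j\le n$.

Define $\mathfrak L^{-n-1}=Z^{-n}[1]$, with $d$ the tautological bijection onto $Z^{-n}$. For $a,b$ of total degree $-n-1$, define their bracket by
$$d[a_\lambda b]=[da_\lambda b]+(-1)^{|a|}[a_\lambda db].$$
The right side lies in $\mathcal F_2A^{-n}[\lambda]$. It is killed by $d$, or by $\pi$ when $n=0$, so the definition makes sense. Brackets of lower degree are set to zero.

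Each Lie conformal axiom in degree $-n-1$ can be checked after applying the injection $d$. It then becomes a sum of instances of the same axiom in degree $-n$ of the envelope, where it holds.

Enlarging the Lie conformal algebra does not change the envelope in degrees $\ge-n$. Let $B$ be the quotient of the envelope by the ideal of elements of degree $<-n$. The map $a\mapsto a+\epsilon\,da$ into $B[\epsilon]$ preserves brackets. This holds in degrees $\ge-n-1$ by construction, and in lower degrees because both sides vanish. The universal property now extends $d$ to $A^{-n-1}$. The derivations $d^2$ and $\pi d$ vanish on generators, which completes the induction.

*Acyclicity.* Let $\delta:\mathfrak L_+\to S^2\mathfrak L_+$ be the leading term of $d$. It extends to a differential on $S(\mathfrak L_+)$. We claim that for $n\ge0$ it gives a bijection
$$\mathfrak L^{-n-1}\longrightarrow\ker\left(\delta:(S^2\mathfrak L_+)^{-n}\to S^3\mathfrak L_+\right).\tag{2.3}$$
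If $\delta a=0$, then $da$ is a closed element of $\mathfrak L^{-n}$. So $da=0$, and $a=0$. Conversely, lift an element of the kernel to $y\in\mathcal F_2A^{-n}$. Then $dy\in Z^{1-n}$, so $dy=dx$ for some $x\in\mathfrak L^{-n}$, and $y-x\in Z^{-n}$ gives a preimage. For $n=0$, read $\pi$ for $d$ on $A^0$ in both arguments.

By (2.3) and induction, $\mathfrak L^{-n}$ has finite-dimensional weight spaces. Its positive weights are at least $(n+1)/\nu$, and $\partial$ is injective on them. Hence $\mathfrak L_+$ is free over $\mathbb C[\partial]$ and satisfies our standing assumptions.

Give $\mathfrak L_+^{-n}$ *arity* $n+1$. Then $(S(\mathfrak L_+),\delta)$ is the cochain complex of a Lie superalgebra positively graded by arity. By (2.3), its $H^1$ is $V_+$ and its $H^2$ is zero. Such a Lie superalgebra is free, so its higher cohomology vanishes as well.

Filter $A$ by the subcomplexes $\bigoplus_n\mathcal F_{m-n}A^{-n}$. The associated graded is $(S(\mathfrak L_+),\delta)$, graded by arity, and the term $m=1$ is $V$. Thus $V\to A$ is a quasi-isomorphism of complexes, and so is its left inverse $\pi$.

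The construction is natural for homomorphisms and derivations. So $d_V$ extends to a differential that preserves $\mathfrak L$ and anticommutes with $d$. The total differential is quadratic. The map $\pi$ remains a quasi-isomorphism, because each weight space of $A$ is finite-dimensional. ∎

### 2.3 Comparison of derived categories

Li's canonical decreasing filtration [Li] has as its $p$-th term the span of the vectors $a^1_{(-k_1-1)}\cdots a^r_{(-k_r-1)}\mathbf 1$ with $k_i\geq0$ and $\sum k_i\ge p$. A conic $B$ is *freely generated* if the associated graded algebra is $S(\mathbb C[\partial]\otimes\mathfrak u_B)$ for some graded space $\mathfrak u_B$. Quadratic algebras are freely generated, and on them Li's filtration is the filtration by depth.

**Theorem 2.3.** *Restriction along a quasi-isomorphism $B\to B'$ of freely generated DG vertex algebras is an equivalence $\mathcal D(B')\simeq\mathcal D(B)$.*

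*Proof.* Take Li's filtration, and refine it by the number of factors. In each weight this is a finite filtration, respected by differentials and homomorphisms. The associated graded is $S(\mathbb C[\partial]\otimes\mathfrak u_B)$, with differential induced from one on $\mathfrak u_B$. In weight $w$ the top quotient is $(\mathfrak u_B)_w$, and the other pieces involve only lower weights. By induction on $w$ and the five lemma, $\mathfrak u_B\to\mathfrak u_{B'}$ is a quasi-isomorphism.

Every finite diagram of modules has a common lower bound on weights. It therefore suffices to treat modules with weights $\ge0$. Among graded modules of this kind, the functor $M\mapsto M_w$ is represented by a module $R_w(B)$. This module has a unique compatible differential killing its generator.

The $R_w(B)$ are small projective generators. So DG modules with weights $\geq0$ are the modules over the DG category with objects $w\ge0$ and morphism complexes $R_w(B)_{w'}$. Quasi-equivalent DG categories have equivalent derived categories [Ke]. It remains to show that $R_w(B)\to R_w(B')$ is a quasi-isomorphism.

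Suppose $B$ is quadratic. Split its modes by the sign of their weight. The PBW theorem gives
$$R_w(B)\cong U(\mathfrak h_{\ge0})\otimes U(\mathfrak h_{<0})_{\ge-w},$$
with the central element set to one. Filter by label, and then by the number of factors, which is bounded for a given label. By (L), the associated graded is
$$S\big(\mathfrak u_B[t^{\pm1}]_{\ge0}\big)\otimes S\big(\mathfrak u_B[t^{\pm1}]_{<0}\big)_{\ge-w},\tag{2.4}$$
with differential induced from $\mathfrak u_B$. This description is natural for all homomorphisms. So the theorem holds when $B$ and $B'$ are both quadratic.

Next consider $\pi:A(V)\to V$ with $V$ freely generated, and omit $d_V$ at first. The cohomology of $\mathfrak u_{A(V)}$ is $\mathfrak u_V$, in resolution degree zero. By (2.4), $R_w(A(V))$ has cohomology only in that degree. This cohomology represents $M\mapsto M_w$ on $V$-modules, so it is $R_w(V)$. Restoring $d_V$ preserves the quasi-isomorphism, since the resolution degree is bounded above.

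The general case follows from these two, by comparing $B\to B'$ with $A(B)\to A(B')$. ∎

**Remark 2.4.** It follows that $\mathcal D(A(V))$ is the derived category of any freely generated resolution of $V$. For ordinary $V$, truncation identifies the objects with cohomology in degree zero with the ordinary $V$-modules.

## 3 The 1-shifted Manin triple and its quantization

From now on $(A,d)$ is any quadratic DG vertex algebra. The Yangian $Y(V)$ of the introduction is the one attached to $A=A(V)$.

### 3.1 The classical double

On $\bar{\mathfrak h}=\mathfrak h/\mathbb C=\mathfrak b\oplus\mathfrak a$, define, in the notation of (2.1),
$$\delta(a_{(n)})=(1+\sigma)\sum\sum_{j\in\mathbb Z}a'_{(j)}\otimes a''_{(n-j-1)}.$$
The leading terms of the Leibniz rule and of $d^2=0$ give the co-Jacobi identity and the cocycle identity
$$\delta[x,y]=[\delta x,\Delta y]+(-1)^{|x|}[\Delta x,\delta y].$$
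Thus $\bar{\mathfrak h}$ is a 1-shifted Lie bialgebra in the sense of [NP], with cobracket valued in a completed tensor product.

Let $\mathfrak d=\bar{\mathfrak h}\oplus\bar{\mathfrak h}^\vee[-1]$, and let $\mathbf c$ be the canonical element of $\bar{\mathfrak h}\widehat\otimes\bar{\mathfrak h}^\vee[-1]$. The double construction [NP, Theorem 2.5, Propositions 2.8 and 2.9], applied to $-\delta$, makes $\mathfrak d$ a Lie algebra. Its bracket extends that of $\bar{\mathfrak h}$ and is determined by
$$[\mathbf c,\Delta x]=\delta x\quad(x\in\bar{\mathfrak h}),\qquad(\delta\otimes1)\mathbf c+[\mathbf c^{13},\mathbf c^{23}]=0.\tag{3.1}$$

The construction is valid in our infinite-dimensional setting. Contracting one factor of $\delta x$ with a homogeneous functional gives a finite sum, so the brackets are defined. The Jacobi identity can be tested against the nondegenerate invariant pairing. There it reduces to the Jacobi, cocycle and co-Jacobi identities of $\bar{\mathfrak h}$.

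**Proposition 3.1.** *The subspaces $\mathfrak l=\mathfrak a\oplus\mathfrak a^\perp$ and $\mathfrak l'=\mathfrak b\oplus\mathfrak b^\perp$ are transverse Lagrangian subalgebras of $\mathfrak d$.*

*Proof.* Both $\mathfrak a$ and $\mathfrak b$ are subalgebras. By the formula for $\delta$, the tensor $\delta\mathfrak a$ has no component in $\mathfrak b\otimes\mathfrak b$, and $\delta\mathfrak b$ has none in $\mathfrak a\otimes\mathfrak a$. The claim follows from (3.1). ∎

Write $\{b_\alpha\}$ for the basis $\{u_{(-n-1)}\}_{n\ge0}$ of $\mathfrak b$, and $\{\xi^\alpha\}=\{\xi_{u,n}\}$ for the dual basis of $\mathfrak a^\perp$. Let
$$\theta=\sum_\alpha b_\alpha\otimes\xi^\alpha$$
be the corresponding part of $\mathbf c$. If $\pi_{\mathfrak b}$ is the projection to $\mathfrak b$, then the brackets of $\mathfrak l$ involving $\mathfrak a^\perp$ are given by
$$(\pi_{\mathfrak b}\otimes1)\big(\delta x-[\theta,\Delta x]\big)=0\quad(x\in\mathfrak a),\tag{3.2}$$
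$$(\pi_{\mathfrak b}\otimes\pi_{\mathfrak b}\otimes1)(\delta\otimes1)\theta+[\theta^{13},\theta^{23}]=0.\tag{3.3}$$

We give $\xi_{u,n}$ the label $-\operatorname{wt}u$. By (L), brackets in $\mathfrak l$ never raise the label. The bracket of $\mathfrak a$, and the $\mathfrak a^\perp$-component of $[\mathfrak a,\mathfrak a^\perp]$, strictly lower it.

### 3.2 The differential

The sums defining a quantization of $\mathfrak l$ are infinite, so their ordering matters. We will read off the correct ordering from induced modules.

A *datum* is an $\mathfrak a$-module $E$ with operators $\xi^\alpha$ of the correct gradings, subject to no relations. It gives a graded $A$-module $\operatorname{Ind}E=U(\mathfrak b)\otimes E$, induced from $\mathfrak a$. It also gives a map $\theta:E\to\mathfrak b\otimes E$, where the sum is finite on each vector for reasons of weight. Extend $\theta$ to $\operatorname{Ind}E$ by
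$$\Theta(me)=(dm)e+(-1)^{|m|}m\,\theta e,\qquad m\in U(\mathfrak b).$$

**Lemma 3.2.** *A datum is an $\mathfrak l$-module if and only if the following hold.*

- **(A)** *For $x\in\mathfrak a$, the map $dx+(-1)^{|x|}x\theta-\theta x:E\to\operatorname{Ind}E$ takes values in $E$.*
- **(B)** *The map $\Theta\theta:E\to\operatorname{Ind}E$ takes values in $\mathfrak b\otimes E$.*

*Proof.* By (2.2), the map in (A) takes values in $E\oplus(\mathfrak b\otimes E)$. Its second component is the left side of (3.2). Next,
$$\Theta\theta=\sum_\alpha(db_\alpha)\xi^\alpha+\sum_{\alpha,\beta}(-1)^{|b_\alpha|}b_\alpha b_\beta\,\xi^\beta\xi^\alpha.\tag{3.4}$$
By (2.2), this takes values in $(\mathfrak b+\mathfrak b^2)\otimes E$. Its image in $S^2\mathfrak b\otimes E$ is half the left side of (3.3). ∎

On an $\mathfrak l$-module we can therefore define operators $q(x)$ and $q(\xi^\alpha)$ by
$$q(x)=dx+(-1)^{|x|}x\theta-\theta x,\qquad\sum_\alpha(-1)^{|b_\alpha|}b_\alpha\otimes q(\xi^\alpha)=-\Theta\theta.\tag{3.5}$$
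They are given by universal series. If $[\ ,\ ]_+$ denotes the component in $\mathbb C\oplus\mathfrak a$, then
$$q(a_{(n)})=a^0_{(n)}+\sum\sum_{k=0}^{n-1}(-1)^{|a'||a''|}a''_{(n-k-1)}a'_{(k)}+(-1)^{|a|}\sum_\alpha[a_{(n)},b_\alpha]_+\,\xi^\alpha.\tag{3.6}$$
The series for $q(\xi^\alpha)$ comes from applying to (3.4) the PBW projection $\operatorname{pr}:U(\mathfrak b)\to\mathfrak b$, for which $\operatorname{pr}(bb')=\frac12[b,b']$. We record two properties of these series.

- **(Q1)** For $y\in\mathfrak l$, the monomials of $q(y)$ have label at most that of $y$. Monomials $\xi\xi'$ have strictly smaller label. This follows from (L).
- **(Q2)** All but finitely many terms of $q(y)$ end in some $\xi_{u,n}$, and for each $u$ only finitely many do. Indeed, $[x,u_{(-n-1)}]_+=0$ for large $n$, and the $\mathfrak b$-factors arising from $d(u_{(-n-1)})$ have depth at least $n$.

Let $Y$ be the algebra spanned by the homogeneous natural endomorphisms of the forgetful functor on $\mathfrak l$-modules. It is a completion of $U(\mathfrak l)$, and it contains the series $q(y)$.

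**Theorem 3.3.** *The map $q$ extends to a derivation of $Y$ with $q^2=0$.*

*Proof.* We extend scalars by $\epsilon,\eta,\zeta$ throughout. The maps $s_\epsilon=1+\epsilon d$ are automorphisms of $A$, and $s_\epsilon s_\eta=s_{\epsilon+\eta}$.

Condition (A) says that $(1+\epsilon\theta)E\subset\operatorname{Ind}E$ is stable under $s_\epsilon(\mathfrak a)$. More precisely,
$$s_\epsilon(x)(1+\epsilon\theta)=(1+\epsilon\theta)(x+\epsilon q(x))\quad\text{on }E.$$
So for any datum satisfying (A), the operators $x+\epsilon q(x)$ define an $\mathfrak a$-module $E^\epsilon$. The map
$$\Phi_\epsilon=1+\epsilon\Theta:\operatorname{Ind}E^\epsilon\to\operatorname{Ind}E,\qquad me\mapsto s_\epsilon(m)(1+\epsilon\theta)e,$$
is bijective and $s_\epsilon$-semilinear. Put $\theta^\epsilon=\theta-\epsilon\Theta\theta$. Expanding the product gives
$$\Phi_\epsilon(1+\eta\theta^\epsilon)=1+(\epsilon+\eta)\theta\quad\text{on }E.\tag{3.7}$$

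Now let $E$ be an $\mathfrak l$-module. By (B), $\theta^\epsilon$ makes $E^\epsilon$ a datum, with operators $\xi^\alpha+\epsilon q(\xi^\alpha)$. We check that it is an $\mathfrak l$-module.

The right side of (3.7) has image stable under $s_{\epsilon+\eta}(\mathfrak a)$. Hence $(1+\eta\theta^\epsilon)E^\epsilon$ is stable under $s_\eta(\mathfrak a)$. So $E^\epsilon$ satisfies (A), and $(E^\epsilon)^\eta=E^{\epsilon+\eta}$ as $\mathfrak a$-modules.

Let $\Theta'$ and $\Phi'_\eta$ be the maps attached to the datum $E^\epsilon$. Then $\Phi_\epsilon\Phi'_\eta=\Phi_{\epsilon+\eta}$, since both sides are $s_{\epsilon+\eta}$-semilinear and they agree on $E$. Put $\theta''=\theta^\epsilon-\eta\Theta'\theta^\epsilon$. Applying (3.7) to $E^\epsilon$ and then to $E$ gives
$$\Phi_{\epsilon+\eta}(1+\zeta\theta'')=\Phi_\epsilon\big(1+(\eta+\zeta)\theta^\epsilon\big)=1+(\epsilon+\eta+\zeta)\theta=\Phi_{\epsilon+\eta}(1+\zeta\theta^{\epsilon+\eta}).$$
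Thus $\theta''=\theta^{\epsilon+\eta}$, which takes values in $\mathfrak b\otimes E$. So $E^\epsilon$ satisfies (B), and $(E^\epsilon)^\eta=E^{\epsilon+\eta}$ as $\mathfrak l$-modules.

By naturality, any $y\in Y$ acts on $E^\epsilon$ as $y+\epsilon q(y)$ for a unique $q(y)\in Y$. This $q$ is a derivation, and $(E^\epsilon)^\eta=E^{\epsilon+\eta}$ says that $q^2=0$. ∎

A *DG $Y$-module* is an $\mathfrak l$-module $E$ with a differential such that $[d_E,y]=q(y)$ for $y\in\mathfrak l$. The trivial module $\mathbb C$ is one. For any $\mathfrak l$-module $E$, so is $E^\epsilon=E\oplus\epsilon E$, with differential $\partial/\partial\epsilon$. It has $E$ as a quotient, so identities in $Y$ can be tested on DG modules.

## 4 Koszul duality

### 4.1 The two functors

**Proposition 4.1.** *For a DG $Y$-module $E$, the operator $D=\Theta+1\otimes d_E$ makes $LE=\operatorname{Ind}E$ a DG $A$-module. The functor $L$ has a DG right adjoint $K$, whose underlying functor is graded coinduction from $\mathfrak a$ to $\mathfrak l$.*

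*Proof.* Assume at first only that $[d_E,y]=q(y)$. The map $x\mapsto[D,x]-dx$ is a 1-cocycle on $\mathfrak h$. It vanishes on $\mathfrak b$, and for $x\in\mathfrak a$ its value kills $E$, by (3.5). Induction on PBW length shows that it is zero. So $D^2$ is a module map. On $E$ we have
$$D^2=d_E^2+[1\otimes d_E,\theta]+\Theta\theta=d_E^2.\tag{4.1}$$
This proves the first claim.

For a DG $A$-module $M$, let $KM$ be the graded part of $\operatorname{Hom}_{U(\mathfrak a)}(U(\mathfrak l),M)$, with evaluation map $\operatorname{ev}:KM\to M$. By PBW, $KM\cong U(\mathfrak a^\perp)^\vee\otimes M$, so its weights are bounded below. Let $\widetilde{\operatorname{ev}}:\operatorname{Ind}KM\to M$ be the induced map.

The composite $(1-\epsilon d_M)\,\widetilde{\operatorname{ev}}\,(1+\epsilon\theta)$ is an $\mathfrak a$-linear map $(KM)^\epsilon\to M[\epsilon]$. Its adjoint is an $\mathfrak l$-linear map $(KM)^\epsilon\to KM[\epsilon]$, which we write as $1-\epsilon d_K$. This says that
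$$[d_K,y]=q(y),\qquad\operatorname{ev}d_K=d_M\operatorname{ev}-\sum_\alpha b_\alpha\operatorname{ev}\xi^\alpha.\tag{4.2}$$
The second equation means that $\widetilde{\operatorname{ev}}$ commutes with the differentials. By (4.1), $\operatorname{ev}d_K^2=0$. Since $q^2=0$, the operator $d_K^2$ is $\mathfrak l$-linear, so it vanishes. Finally, (4.2) shows that
$$\operatorname{Hom}_A(LE,M)=\operatorname{Hom}_{\mathfrak a}(E,M)=\operatorname{Hom}_{\mathfrak l}(E,KM)$$
is an isomorphism of complexes. ∎

### 4.2 The equivalence

**Theorem 4.2.** *The functors $K$ and $L$ preserve quasi-isomorphisms, and the unit and counit are quasi-isomorphisms. Hence $\mathcal D(A)\simeq\mathcal D(Y)$, with $A$ corresponding to $\mathbb C$.*

*Proof.* Every filtration below is finite in each weight.

*Step 1: $KM$ is acyclic if and only if $M$ is.* Let $G_s$ consist of those $\phi\in KM$ such that $\operatorname{ev}(y\phi)=0$ for all monomials $y$ in the $\xi$'s of label $<-s$.

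Move the factors from $\mathfrak a$, whose labels are positive, to the left. This shows that for $\phi\in G_s$, the value $\operatorname{ev}(y\phi)$ vanishes for every monomial $y$ in $\mathfrak l$ of label $<-s$. It also vanishes if $y$ has label $-s$ and contains a factor from $\mathfrak a$. So the action of $\mathfrak l$ is filtered, and $\mathfrak a$ acts by zero on the associated graded.

By (4.2),
$$(-1)^{|y|}\operatorname{ev}(y\,d_K\phi)=d_M\operatorname{ev}(y\phi)-\sum_\alpha b_\alpha\operatorname{ev}(\xi^\alpha y\phi)-\operatorname{ev}(q(y)\phi).$$
Together with (Q1), this shows that $d_K$ preserves $G_s$. On the associated graded the middle term disappears. The last term contributes only through the label-preserving linear part $q_0:\mathfrak a^\perp\to\mathfrak a^\perp$ of $q$. Thus
$$\operatorname{gr}KM=\mathcal S\otimes M$$
is a tensor product of complexes, where $\mathcal S$ is dual to $(\operatorname{gr}U(\mathfrak a^\perp),q_0)$.

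If $M$ is acyclic, then so is $KM$. Otherwise, let $w$ be the least weight with $H(M)_w\ne0$. Since $\mathcal S$ is the sum of $\mathbb C$ and terms of positive weight, $H(KM)_w=H(M)_w\neq0$.

*Step 2: $LE$ is acyclic if and only if $E$ is.* Filter $U(\mathfrak b)\otimes E$ decreasingly by the depth of the first factor. By (L), $D$ does not lower depth. Depth rises whenever a commutator is taken, and whenever a mode in $\mathfrak a$, whose depth is negative, is absorbed into $E$.

What remains is $d_0\otimes1+1\otimes d_E+\theta_0$. Here $d_0$ preserves the label of the first factor, while $\theta_0$, the depth zero part of $\theta$, raises it. Filtering again by label leaves the tensor product $(S(\mathfrak b),d_0)\otimes E$. We conclude as in Step 1.

*Step 3: the counit is a quasi-isomorphism.* Filter $LKM=U(\mathfrak b)\otimes KM$ by the sum of the label and the filtration $G$. By (L) and Step 1, the associated graded is a tensor product $\mathcal T\otimes M$, where $\mathcal T=S(\mathfrak b)\otimes\mathcal S$ has differential $d_0+q_0^*+\theta$.

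Identify $\mathcal S$ with $S(\mathfrak b[1])$ by symmetrization, and let $j$ be its polynomial degree. The operator $\xi^\alpha$ is the partial derivative along $b_\alpha$, plus terms that do not lower $j$. The operators $d_0$ and $q_0^*$ preserve $j$.

Filtering $\mathcal T$ by cohomological degree plus $j$ therefore leaves only the Koszul differential on $S(\mathfrak b)\otimes S(\mathfrak b[1])$. This is acyclic in positive weight. So the inclusion of the lowest filtration term $M\subset LKM$ is a quasi-isomorphism. The counit is left inverse to it.

Steps 1 and 2, applied to cones, show that $K$ and $L$ preserve and detect quasi-isomorphisms. By Step 3 and the triangle identity, $L$ takes the unit to a quasi-isomorphism. So the unit is one. ∎

## 5 Meromorphic tensor products and fusion

### 5.1 Normal ordering at several points

Fix distinct points $z_1,\dots,z_n\in\mathbb C$, and write
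$$\mathcal K_z=\mathbb C[t,(t-z_i)^{-1}]=\mathbb C[t]\oplus\mathcal K_z^-,$$
where $\mathcal K_z^-$ consists of the functions vanishing at infinity. For $a\in A$ and $f\in\mathcal K_z$, define an operator on $M_1\otimes\dots\otimes M_n$ by
$$a_f=\sum_i\operatorname{Res}_{t=z_i}f(t)\,a^{(i)}(t-z_i),$$
where $a^{(i)}$ is the field of $a$ on $M_i$.

The operators with $a\in\mathfrak L$ give an action of the Lie algebra $\mathfrak h_z=\mathfrak b_z\oplus\mathbb C\oplus\mathfrak a$, where $\mathfrak b_z=\mathfrak u\otimes\mathcal K_z^-$. Expansion at infinity, denoted $\iota$, is a homomorphism from $\mathfrak h_z$ to a completion of $\mathfrak h$. It is the identity on $\mathbb C\oplus\mathfrak a$.

Let $w_0,w_1,\dots$ run periodically through the $z_i$. Put $p_k=\prod_{j<k}(t-w_j)$ and $g_k=1/p_{k+1}$. Newton's expansion
$$\frac1{t_1-t_2}=\sum_{k\ge0}g_k(t_1)p_k(t_2)\tag{5.1}$$
converges formally both as $t_2\to z_i$ and as $t_1\to\infty$.

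**Lemma 5.1.** *For $a,b\in A$ and $f\in\mathcal K_z$,*
$$(:\!ab\!:)_f=\sum_{k\ge0}\left(a_{g_k}b_{fp_k}+(-1)^{|a||b|}b_{fg_k}a_{p_k}\right).\tag{5.2}$$

*Proof.* The sum is finite on each vector, since $p_k$ vanishes to high order at every $z_i$. By (5.1), the terms in which $a$ and $b$ act on the same factor give (2.2) on that factor. When they act on different factors, the two sums are double residues with kernels $f(t_2)/(t_1-t_2)$ and $f(t_2)/(t_2-t_1)$. These cancel. ∎

In particular, for $a$ of positive weight and $f\in\mathcal K_z^-$, the image of $a_f$ lies in the image of $\mathfrak b_z$. So the coinvariants
$$\operatorname{CB}_z(M_1,\dots,M_n)=\Big(\bigotimes M_i\Big)\Big/\mathfrak b_z\Big(\bigotimes M_i\Big)$$
form a quotient complex, and they may be defined using all fields of positive weight. We call this complex the *conformal blocks*. For one module at the origin it is $M/C_1(M)$. For two modules it is Nahm's quotient of their fusion product.

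### 5.2 The 1-shifted meromorphic $r$-matrix

Differentiation in $t$ is a derivation of $\bar{\mathfrak h}$ compatible with $\delta$. It induces a derivation of $\mathfrak l$, given by $Tu_{(n)}=nu_{(n-1)}$ and $T\xi_{u,n}=n\xi_{u,n-1}$. Define
$$\mathbf r(z)=\sum_u\sum_{m,k\ge0}(-1)^m\binom{m+k}m\frac{\xi_{u,m}\otimes u_{(k)}-u_{(m)}\otimes\xi_{u,k}}{z^{m+k+1}}.\tag{5.3}$$
Writing $\xi_{u,m}=\xi_ut^m$, this is the expansion at large $z$ of
$$\sum_u\frac{\xi_u\otimes u-u\otimes\xi_u}{t_1+z-t_2}.$$
The sum is finite on each vector in a tensor product of two modules. The last two identities of (1.1) are immediate.

For DG $Y$-modules $E_i$, let $E=\bigotimes\{E_i,z_i\}$ be their tensor product, on which $y\in\mathfrak l$ acts by $\Delta_z(y)=\sum_i(\tau_{z_i}y)^{(i)}$. Set
$$d_E=\sum_id_{E_i}+\sum_{i<j}\mathbf r^{ij}(z_i-z_j).$$
This action no longer respects weights. However, each vector is killed by all $\xi_{u,m}$ with $\operatorname{wt}u$ large. By (Q2), the series $q(y)$ are therefore finite on each vector of $E$.

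**Theorem 5.2.** *We have $d_E^2=0$ and $[d_E,\Delta_zy]=\Delta_z(qy)$ for $y\in\mathfrak l$. Consequently $(\mathfrak l,T,q,\mathbf r)$ is a DG 1-shifted Yangian. Moreover,*
$$\operatorname{CB}_z(LE_1,\dots,LE_n)=\bigotimes\{E_i,z_i\}.\tag{5.4}$$

*Proof.* Let $X=\bigotimes LE_i$, with its total differential $D$. For $b_\alpha=u_{(-m-1)}$, put $b_{\alpha,i}=u\otimes(t-z_i)^{-m-1}$. These elements form a basis of $\mathfrak b_z$.

The element $b_{\alpha,i}$ acts as $b_\alpha$ on the $i$-th factor, plus
$$\sum_{j\ne i}\sum_{k\ge0}\binom{-m-1}k(z_j-z_i)^{-m-k-1}u_{(k)}^{(j)}.\tag{5.5}$$
These extra terms have smaller weight than $b_\alpha$. By PBW and triangularity, $X=U(\mathfrak b_z)\otimes E$. Thus $X$ is the $\mathfrak h_z$-module induced from the $\mathfrak a$-module $E$.

On $E$ we have $D=\sum_i(d_{E_i}+\theta^{(i)})$. Rewriting each $\theta^{(i)}$ using (5.5) gives
$$D|_E=d_E+\theta_z,\qquad\theta_z=\sum_{\alpha,i}b_{\alpha,i}\otimes(\xi^\alpha)^{(i)}.\tag{5.6}$$
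Since $\mathfrak b_zX$ is a subcomplex with quotient $E$, this proves $d_E^2=0$ and (5.4). The binomial expansion of $(t-z_i)^{-m-1}$ gives
$$(\iota\otimes1)\theta_z=\sum_\alpha b_\alpha\otimes\Delta_z\xi^\alpha.\tag{5.7}$$

Let $x=a_f\in\mathfrak a$. Reduce the identity $[D,x]=(da)_f$ on $E$ modulo $\mathfrak b_zX$. By (5.2) and (5.6),
$$[d_E,x]=a^0_f+\sum\sum_k(-1)^{|a'||a''|}a''_{(fg_k)_+}a'_{p_k}+(-1)^{|x|}\sum_{\alpha,i}[x,b_{\alpha,i}]_+(\xi^\alpha)^{(i)},$$
where $(fg_k)_+$ is the polynomial part. Polynomial parts and total residues depend only on expansions at infinity. By (5.1) and (5.7), the right side is therefore (3.6) evaluated through $\Delta_z$.

Next, $D^2=0$ and $d_E^2=0$ give $[1\otimes d_E,\theta_z]=-\Theta_z\theta_z$. Here $\Theta_z\theta_z$ is (3.4) with $\theta_z$ in place of $\theta$. Apply $\operatorname{pr}$ and $\iota$, and take the coefficient of a fixed $b_\beta$.

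For $f\in\mathcal K_z^-$, formula (5.2) writes $(da)_f$ on $E$ as a sum of terms in $\mathfrak b_z$, $\mathfrak b_z\mathfrak b_z$ and $\mathfrak b_z\mathfrak a$. The coefficient of $b_\beta$ depends on only finitely many terms of the expansions at infinity of $f$ and of $\sum g_k\otimes p_k$. By (5.1), the latter expansion is $\sum t^{-k-1}\otimes t^k$. So this coefficient is the one given by (2.2) for the Laurent series $\iota f$.

The term of (3.4) quadratic in $\theta_z$ is also compatible with $\iota$, because $\iota$ preserves brackets. By (5.7) and (3.5), we obtain $[d_E,\Delta_z\xi^\beta]=\Delta_z(q\xi^\beta)$.

Now take one, two and three modules. One module gives $\tau_zq=q\tau_z$, and two give (1.2). Given (1.2), the equation $d_E^2=0$ for three modules is (1.3). ∎

### 5.3 Conformal blocks and fusion

**Theorem 5.3.** *The left derived functor of $\operatorname{CB}_z$ takes $(M_1,\dots,M_n)$ to $\bigotimes\{KM_i,z_i\}$. In particular, $K$ is the left derived functor of $M\mapsto M/C_1(M)$.*

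*Proof.* The counit $LKM\to M$ is a functorial resolution. By (5.4) and the standard criterion for derived functors [DHKS], it suffices to show that $\operatorname{CB}_z$ preserves all quasi-isomorphisms between modules of the form $LE$.

For one point, (4.2) gives a natural chain map $KM\to M/\mathfrak bM$. When $M=LE$, it is left inverse to the unit, so it is a quasi-isomorphism. Since $K$ preserves quasi-isomorphisms, this case follows.

For several points, filter $\operatorname{CB}_z$ by the image of the increasing total weight filtration. This filtration is natural, exhaustive and bounded below. By (5.5), its associated graded on modules $LE_i$ is the tensor product of the one-point coinvariants. ∎

For a DG module $W$, let $\overline W=\prod_wW_w$, taken in each degree. The operators $a_f$ act on $\overline W$ through their expansions at infinity. By (5.1), they satisfy (5.2) there as well.

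Let $\operatorname{Int}_z(M_1,\dots,M_n;W)$ be the complex of maps $\bigotimes M_i\to\overline W$ that commute with all $a_f$. By (5.2), it is enough to impose this for $a\in\mathfrak L$. For two ordinary modules over a vertex operator algebra, placed at $(z,0)$, this condition is the Jacobi identity for the $P(z)$-intertwining maps of [HLZ].

**Theorem 5.4.** *There is a natural isomorphism of complexes*
$$\operatorname{Int}_z(LE_1,\dots,LE_n;W)\cong\operatorname{Hom}_{\mathfrak l}\Big(\bigotimes\{E_i,z_i\},\overline{KW}\Big).$$
*If $A=A(V)$ and $V,M_i,W$ are ordinary, then*
$$\operatorname{Int}_z(M_1,\dots,M_n;W)\cong H^0\operatorname{Hom}_{\mathfrak l}\Big(\bigotimes\{KM_i,z_i\},\overline{KW}\Big).$$

*Proof.* Keep the notation of Theorem 5.2. The module $X$ is induced from $E$, and $\overline{KW}$ is coinduced from $\overline W$. So both sides are $\operatorname{Hom}_{\mathfrak a}(E,\overline W)$.

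An $\mathfrak l$-linear map $E\to\overline{KW}$ commutes with each $q(y)$, since that series is finite on each vector of $E$ and in each weight of the target. The right side is thus a complex. The two differentials agree by (4.2), (5.6) and (5.7).

In the ordinary case, $LKM_i$ is a resolution of $M_i$ in degrees $\le0$. The complex on the left then vanishes in negative degrees. Its degree zero cocycles are the intertwining maps that factor through $H^0(X)=\bigotimes M_i$. ∎

We now describe the fusion product itself, as a completion in the manner of [KL]. For $X=\bigotimes M_i$, let $F^pX$ be spanned by the vectors
$$a^1_{f_1}\cdots a^r_{f_r}m,\qquad a^j\in\mathfrak L_+,\quad f_j=O(t^{-k_j-1}),\quad k_j\ge0,\quad\sum k_j\ge p.$$
For $a\in\mathfrak L_+$, commuting $a_f$ to the right shows that $a_fF^p\subset F^{p+k}$ whenever $f=O(t^{-k-1})$ with $k\in\mathbb Z$. By (5.2), the differential preserves $F^p$. Hence
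$$\widehat\boxtimes_zM_i=\varprojlim X/F^pX$$
is a complex with a continuous action of the modes.

An intertwining map sends $F^p$ to weights at least $p$ plus a constant. So intertwining maps are exactly the continuous module maps $\widehat\boxtimes_zM_i\to\overline W$. The *completed derived fusion product* is $\widehat\boxtimes_zLKM_i$.

**Theorem 5.5.** *For $E=\bigotimes\{E_i,z_i\}$,*
$$\widehat\boxtimes_zLE_i\cong\varprojlim_p\big(U(\mathfrak b)/F^p\big)\otimes E,\qquad D|_E=d_E+\sum_\alpha b_\alpha\otimes\Delta_z\xi^\alpha,$$
*where $F^p$ is the depth filtration. This is the completion of $LE$. It depends on the $E_i$ only up to quasi-isomorphism, and its quotient by the closure of the image of $\mathfrak b$ is the complex $E$.*

*Proof.* We have $X=U(\mathfrak b_z)\otimes E$. Expansion at infinity identifies the associated graded Lie algebras of $\mathfrak b_z$ and $\mathfrak b$. It therefore identifies $U(\mathfrak b_z)/F^p$ with $U(\mathfrak b)/F^p$. The formula for $D$ and the last claim follow from (5.6) and (5.7).

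For invariance, filter by depth and then by the weight of $E$, which both $\mathbf r$ and $\theta_0$ strictly lower. This leaves $(S(\mathfrak b),d_0)\otimes\bigotimes E_i$ with the tensor product differential. A quasi-isomorphism of the $E_i$ thus induces one on each $X/F^pX$, and hence on the limit. ∎

For an ordinary module $M$ over an ordinary $V$, put $h_j(M)=H^{-j}(KM)$. Thus $h_0(M)=M/C_1(M)$.

**Corollary 5.6.** *The derived conformal blocks of ordinary modules $M_i$ are computed by a differential on $\bigotimes_ih_\bullet(M_i)$, whose coefficients are polynomials in the $(z_i-z_j)^{-1}$. In particular, the following hold.*

- *There is an exact sequence*
$$\big(h_1(M)\otimes h_0(N)\big)\oplus\big(h_0(M)\otimes h_1(N)\big)\to h_0(M)\otimes h_0(N)\to\operatorname{CB}_z(M,N)\to0.$$
*The spurious states are the image of the first map. There are none if $h_1(M)=h_1(N)=0$.*
- *Suppose each $M_i$ has finite-dimensional weight spaces and each $h_\bullet(M_i)$ is finite-dimensional. Then $\operatorname{ch}M_i/\operatorname{ch}V$ is a finite sum of powers of the character variable. The Euler characteristic of the derived conformal blocks is the product of the values of these sums at $1$.*

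*Proof.* Choose weight-preserving contractions of the $KM_i$ onto their cohomology. The perturbation $\sum\mathbf r^{ij}(z_i-z_j)$ strictly lowers total weight. So the homological perturbation lemma applies, with finite sums on each vector. This gives the differential.

The exact sequence is its computation in degree zero, where $H^0$ of the derived blocks is $\operatorname{CB}_z(M,N)$. Finally, $M\simeq LKM$, whose underlying graded space is $A(V)\otimes KM$. Therefore $\operatorname{ch}M=\operatorname{ch}V\cdot\sum_j(-1)^j\operatorname{ch}h_j(M)$. ∎

### 5.4 Some specializations

When $\mathfrak u$ is finite-dimensional, (Q2) shows that $q$ preserves $U(\mathfrak l)$, so $Y$ may be replaced by $U(\mathfrak l)$. We give three such cases.

**Affine algebras.** The universal affine vertex algebra at any level $k$ is quadratic, with $d=0$. Here $\mathfrak l=(T^*[-1]\mathfrak g)[t]$, and for $x\in\mathfrak g$,
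$$q(x_{(n)})=\sum_u\sum_{m<n}[x,u]_{(n-m-1)}\,\xi_{u,m}+kn\sum_u(x,u)\,\xi_{u,n-1}.$$
This is the algebra of [NP] for Yang's $r$-matrix, up to normalization and a shift of level caused by ordering. Theorems 4.2 and 5.4 identify its modules and tensor products with those of the affine algebra.

**The Virasoro algebra.** Here $\mathfrak l$ is spanned by the $L_n$ with $n\ge-1$ and the elements $\xi_m$ dual to $L_{-m}$ with $m\ge2$. We have
$$q(L_n)=\sum_{m=2}^{n+1}(n+m)L_{n-m}\,\xi_m+\frac c{12}(n^3-n)\,\xi_n,$$
where the last term is absent for $n<2$.

**W-algebras.** The reduced BRST complex of Kac and Wakimoto [KW] is generated by finitely many fields of positive weight, with linear operator products and a quadratic differential. It contains the freely generated algebra $\mathcal W^k(\mathfrak g,f)$ as a quasi-isomorphic subalgebra. By Theorems 2.3 and 4.2, for every $k$ and $f$ the category $\mathcal D(\mathcal W^k(\mathfrak g,f))$ is the derived category of a DG 1-shifted Yangian generated by finitely many currents. Its differential is given explicitly by (3.4)–(3.6), and its $r$-matrix by (5.3).
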